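\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{notation}{Notation}[section]
\newtheorem{example}{Example}[section]
\newtheorem{algorithm}{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathrm{R}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Zer}{\mathrm{Zer}}
\newcommand{\card}{\mathrm{card}}
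\newcommand{\wt}{\mathrm{wt}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Complexity of semi-algebraic skeleta]
{Complexity of semi-algebraic skeleta and the Basu--Percival conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\R$ be a real closed field and $S\subset\R^k$ a semi-algebraic set defined
by a closed formula involving $s$ polynomials of degree at most $d$.
We construct closed semi-algebraic subsets
$Z^{(0)}\subset\cdots\subset Z^{(k-1)}\subset S$ such that
$\dim Z^{(i)}\le i$ and the pair $(S,Z^{(i)})$ is $i$-connected.
The set $Z^{(i)}$ is cut out of $S$ by a ball and a single equation of degree at most
\[
(720\,sd)^{2\binom{k+i+1}{i+1}}\;\le\;(720\,sd)^{4k^{i+1}},
\]
and such a chain up to $Z^{(\ell)}$ can be computed with complexity
$(2sd)^{O(k^{\ell+2})}$.
This proves a conjecture of Basu and Percival, which asks for a quantitative
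semi-algebraic version of Nori's basic lemma, and strengthens it from homology
to homotopy. Singly exponential bounds were previously known for $i\le1$.
As an application, we show that in each fixed degree the homology of $S$ has a
basis of semi-algebraic cycles of singly exponential complexity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many algorithms in real algebraic geometry study a semi-algebraic set through a
subset of small dimension. A finite set of sample points meets all of its
connected components, and a curve, the roadmap, records which of these points
lie in the same component \cite{Canny,BPR-roadmap}. Both objects have singly
exponential complexity. The $i$-skeleton of a triangulation plays the same role
in dimension $i$, but the bounds obtained from triangulations are doubly
exponential in the number of variables, even for small $i$
\cite[Chapter~5]{BPR}.

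Basu and Percival \cite{BP} conjectured that for every $i$ there is a substitute
for the $i$-skeleton of singly exponential complexity, and they constructed one
for $i=1$. In this paper we prove their conjecture. We begin by defining the
objects involved.

\subsection{Skeleta of semi-algebraic sets}

Throughout, $\R$ is a real closed field and $\D\subset\R$ is an ordered domain.
A topological statement about finitely many closed and bounded semi-algebraic
sets is read in a common semi-algebraic triangulation, realized over
$\mathbb R$. Closed sets which are unbounded are first intersected with a
sufficiently large ball. This is how homology is defined in
\cite[Chapter~6]{BPR}, and for $\R=\mathbb R$ it gives the usual notions.

Recall that a pair $(S,Z)$ is \emph{$i$-connected} if, for $0\le q\le i$, every
map of a $q$-disk into $S$ which sends the boundary into $Z$ is homotopic,
relative to the boundary, to a map into $Z$. Every pair is $(-1)$-connected.

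\begin{definition}[Skeleton]
Let $S\subset\R^k$ be a closed semi-algebraic set. An \emph{$i$-skeleton} of $S$
is a closed semi-algebraic subset $Z\subset S$ such that $\dim Z\le i$ and
$(S,Z)$ is $i$-connected.
\end{definition}

If $Z$ is an $i$-skeleton of $S$, then up to homotopy $S$ is obtained from $Z$
by attaching cells of dimension greater than $i$. In particular, with any
coefficients,
\begin{equation}\label{eqn:vanishing}
\HH_q(S,Z)=0\qquad(0\le q\le i).
\end{equation}

\subsection{Complexity of sets and of algorithms}

\begin{notation}
Let $\cP\subset\R[X_1,\ldots,X_k]$ be finite. A \emph{$\cP$-closed formula} is
built from the atoms $P\ge0$ and $P\le0$, $P\in\cP$, using conjunctions and
disjunctions only. The set that it defines is called \emph{$\cP$-closed}.
We write $\Zer(F)$ for the set of zeros in $\R^k$ of a polynomial $F$.
For $E\subset\R^j\times\R^r$, $I\subset\R^j$ and $y\in\R^j$, we put
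$E_I=E\cap(I\times\R^r)$ and $E_y=E_{\{y\}}$.
\end{notation}

We measure complexity as in \cite{BP}.

\begin{definition}[Complexity]
A quantifier-free formula involving $s$ polynomials of degree at most $d$, and
the set that it defines, have \emph{complexity at most} $sd$.
The \emph{complexity of an algorithm} counts its arithmetic operations and
comparisons in $\D$.
\end{definition}

A complexity bound $C$ is always assumed to be at least $2$. All constants
implied by $O(\cdot)$ are absolute.

\subsection{The conjecture of Basu and Percival}

The basic lemma of Beilinson and Nori \cite{Beilinson,Nori} provides, in every
complex affine variety, a chain of subvarieties $Z$ of dimensions at most
$i=0,1,\ldots$ satisfying \eqref{eqn:vanishing}. The following is a quantitative
real counterpart. Homology is taken with coefficients in a field.

\begin{conjecture*}[{\cite[Conjecture~1]{BP}}]
Let $S\subset\R^k$ be defined by a closed formula of complexity at most $C$, and
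let $n=\dim S$. There are closed semi-algebraic subsets
$Z^{(0)}\subset\cdots\subset Z^{(n-1)}$ of $S$ such that $\dim Z^{(i)}\le i$,
$\HH_q(S,Z^{(i)})=0$ for $0\le q\le i$, and $Z^{(i)}$ has complexity
$C^{O(k^{i+1})}$. For $0\le\ell\le n-1$, closed formulas for such sets
$Z^{(0)},\ldots,Z^{(\ell)}$ can be computed with complexity $C^{k^{O(\ell)}}$.
\end{conjecture*}

Here is a summary of what we prove. Precise statements follow.

\begin{theorem*}[Informal statement of the main result]
The conjecture is true. The sets $Z^{(i)}$ can be taken to be $i$-skeleta. They
can be obtained by intersecting $S$ with a ball and with real algebraic sets
which depend only on the polynomials defining $S$, and not on the formula.
\end{theorem*}

\subsection{Quantitative results}

For $0\le i\le k-1$ set
\[
e(k,i)=\binom{k+i+1}{i+1}.
\]
Since $i+1\le k$, we have
\begin{equation}\label{eqn:e}
e(k,i)\le\frac{(2k)^{i+1}}{(i+1)!}\le 2k^{i+1}
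\qquad\text{and}\qquad e(k,i)\le4^k .
\end{equation}

\begin{theorem}[Skeleta of singly exponential complexity]\label{thm:main}
Let $\cP\subset\D[X_1,\ldots,X_k]$ consist of at most $s$ polynomials of degree
at most $d$, where $s,d\ge1$, and let $0\le\ell\le k-1$. There are a closed ball
$\BB=\{B\ge0\}$, with $B\in\D[X_1,\ldots,X_k]$ of degree $2$, and non-negative
polynomials $F_0,\ldots,F_\ell\in\D[X_1,\ldots,X_k]$, with the following
properties for $0\le i\le\ell$.
\begin{enumerate}[(a)]
\item $\Zer(F_0)\subset\cdots\subset\Zer(F_\ell)$, and $\dim\Zer(F_i)\le i$.
\item $\deg F_i\le(720\,sd)^{2e(k,i)}$.
\item For every $\cP$-closed set $S$, the inclusion $S\cap\BB\hookrightarrow S$
is a homotopy equivalence, and
\[
Z^{(i)}(S):=S\cap\BB\cap\Zer(F_i)
\]
is an $i$-skeleton of $S$.
\end{enumerate}
\end{theorem}

The basic lemma also lets one prescribe a subset of the skeleton, and it yields
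a cellular filtration. Both features carry over.

\begin{corollary}[Quantitative basic lemma]\label{cor:basic}
In the situation of Theorem~\ref{thm:main}, let $W\subset S$ be $\cP$-closed
sets, let $0\le i\le\ell$, and put $Z^{(-1)}(S)=\emptyset$.
\begin{enumerate}[(a)]
\item If $\dim W\le i$, then $W\cup Z^{(i)}(S)$ is an $i$-skeleton of $S$.
\item The group $\HH_q(Z^{(i)}(S),Z^{(i-1)}(S);\Z)$ vanishes for $q\ne i$, and
is free for $q=i$.
\end{enumerate}
\end{corollary}

\subsection{Algorithmic result}

\begin{theorem}[Algorithm for computing skeleta]\label{thm:alg}
There is a deterministic algorithm which, given $\cP$ and $\ell$ as in
Theorem~\ref{thm:main}, computes polynomials $B,F_0,\ldots,F_\ell$ with the
properties stated there. Its complexity is
\[
(2sd)^{O(k\,e(k,\ell))}\le(2sd)^{O(k^{\ell+2})}.
\]
\end{theorem}

\begin{corollary}\label{cor:conjecture}
The conjecture of Basu and Percival holds over every real closed field.
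\end{corollary}

\begin{remark}
The integer $\ell$ is part of the input, and $F_i$ may depend on it. The
dependence is only through a choice of linear coordinates, made in
Step~\ref{step:loop}(b) of Algorithm~\ref{alg:main}.
\end{remark}

\subsection{Semi-algebraic bases of homology groups}

The main theorem of \cite{BP} gives a basis of $\HH_1(S)$ consisting of
semi-algebraic circles of singly exponential complexity. It is pointed out there
that for the higher homology groups even the existence of such a basis was
unknown. Theorem~\ref{thm:main} supplies one in every fixed degree.

\begin{theorem}[Semi-algebraic bases]\label{thm:basis}
Let $S\subset\R^k$ be defined by a closed formula of complexity at most $C$, let
$\FF$ be a field, and let $0\le i\le k-1$. There are closed and bounded
semi-algebraic sets $\Gamma_1,\ldots,\Gamma_b\subset S$, of dimension $i$ and
complexity $C^{k^{i+O(1)}}$, such that each $\HH_i(\Gamma_a;\FF)$ is
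one-dimensional and the inclusions induce an isomorphism
\[
\bigoplus_{a=1}^b\HH_i(\Gamma_a;\FF)\longrightarrow\HH_i(S;\FF).
\]
For $\FF=\Q$ and each fixed $i$, formulas for these sets can be computed with
singly exponential complexity.
\end{theorem}

\section{Background, significance and prior work}

\subsection{Singly and doubly exponential constructions}

Cylindrical algebraic decomposition \cite{Collins} eliminates one variable at a
time, and each elimination is applied to the output of the preceding one. It
produces triangulations, and hence skeleta of all dimensions, of complexity
$(2sd)^{2^{O(k)}}$. Sample points give $0$-skeleta of complexity $(2sd)^{O(k)}$
\cite[Chapter~13]{BPR}. A roadmap need not satisfy \eqref{eqn:vanishing} for
$i=1$, but Basu and Percival \cite[Theorem~3]{BP} constructed a curve which
does, of complexity $C^{O(k^2)}$. We know of no earlier singly exponential bound
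for any $i\ge2$.

A different line of work computes, for fixed $\ell$ and with singly exponential
complexity, the first $\ell$ Betti numbers \cite{BPR-first,Basu-few}, a
simplicial complex $\ell$-equivalent to $S$ \cite{BK-replacement}, and the maps
induced in homology up to degree $\ell$ \cite{BK-functor}. The output of these
algorithms is combinatorial or linear-algebraic, whereas the conjecture asks for
subsets of $S$.

\subsection{Significance of Theorems~\ref{thm:main} and \ref{thm:alg}}

The difficulty in the conjecture is that \eqref{eqn:vanishing} is not preserved
when $Z$ is enlarged. It requires $\HH_{i-1}(Z)\to\HH_{i-1}(S)$ to be injective.
If one adds $i$-chains to $Z$ in order to kill the kernel, they may meet $Z$ and
each other, and so create new $(i-1)$-cycles. For the same reason, the image of a
highly connected map into $S$ need not be a skeleton. Our construction accounts
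for all such intersections from the start.

By \eqref{eqn:e}, the exponent in Theorem~\ref{thm:main} is smaller than the
conjectured one by a factor of order at least $(i+1)!/2^{i+1}$, and it never
exceeds $2^{O(k)}$. The same construction therefore matches the bound for sample
points when $i=0$, and the bound from cylindrical decomposition when $i=k-1$.
We do not know whether the exponent can be made polynomial in $k$ uniformly
in $i$.

Since $\Zer(F_i)$ does not depend on the formula, the skeleta are compatible
with inclusions. For example, consider a filtration of $S$ by the sublevel sets
of a polynomial map, restricted to finitely many parameter values, and put the
polynomials defining these sublevel sets into $\cP$. The resulting persistence
modules in degrees less than $i$ do not change when $S$ is replaced by
$Z^{(i)}(S)$.

\subsection{Related work, and prior work on which the proof draws}

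Our construction resembles the method used by Banerjee and Basu \cite{BB} to bound
the complexity of semi-algebraic multi-persistence modules. They regard some
coordinates as parameters and eliminate all the others in one block. This gives
polynomials in the parameters which control the topology of the fibers. The
eliminations are nested only to a depth determined by the homological degree, a
feature inherited from \cite{Basu-few,BK-replacement}. We eliminate in blocks
for all the projections $\R^k\to\R^j$ at once, and we use the resulting
polynomials as the equations of the skeleton.

The other ingredients also have precedents. Sweeping by one coordinate, with
recursive calls on finitely many special fibers, is the scheme of Canny's
roadmap \cite{Canny} and of \cite{BP}, where it is suggested that an induction of
this kind should prove the conjecture. Changing coordinates so that a
hypersurface becomes finite over a hyperplane is a step in the proof of the
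triangulation theorem \cite[Chapter~9]{BCR} and in Nori's proof of the basic
lemma \cite{Nori}. Singly exponential control of the homotopy types of fibers, by
perturbation and Thom's isotopy lemma, is due to Basu and Vorobjov \cite{BV}.
Proposition~\ref{prop:bif} below is a variant of their argument, with the
product-of-degrees bound that we need. Its algebraic part uses the standard
deformation of the critical point method \cite[Chapter~12]{BPR}.

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:alg}}

\subsection{Outline of the construction}

For $j=k,k-1,\ldots,0$ we construct algebraic sets $V_{j,m}\subset\R^k$ which cut
out an $m$-skeleton in \emph{every} fiber of $S\cap\BB$ over $\R^j$. A fiber over
$\R^{j-1}$ is a one-parameter family of fibers over $\R^j$. To get an
$m$-skeleton of it, we take the $(m-1)$-skeleta of all members of the family,
together with the $m$-skeleta of finitely many special members:
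\begin{equation}\label{eqn:recursion}
V_{j-1,m}=V_{j,m-1}\cup\bigl(V_{j,m}\cap\Zer(Q_{j,m})\bigr).
\end{equation}
The polynomial $Q_{j,m}(X_1,\ldots,X_j)$ vanishes wherever the fibers, or their
$(m-1)$-skeleta, change topology.

Two observations make this efficient. First, after a linear change of
coordinates in $\R^j$, the polynomial $Q_{j,m}$ has finitely many zeros on every
line parallel to the $X_j$-axis. Thus one hypersurface serves for all fibers,
however degenerate, and we never stratify the base or take limits of skeleta.
Second, $Q_{j,m}$ has to control $V_{j,m-1}$, but not $V_{j,m}$. So it depends
only on polynomials $Q_{j',m'}$ with $m'<m$, and it is the result of $m+1$ nested
eliminations, although the construction has $k$ stages.

\subsection{Topological preliminaries}

We use the following standard properties of finite polyhedra
$A\subset A'\subset A''$ and $A^*$, all subcomplexes of one complex
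\cite[Section~4.1]{Hatcher}.

\begin{enumerate}
\item[(C1)] If $(A',A)$ and $(A'',A')$ are $m$-connected, then so is $(A'',A)$.
\item[(C2)] If $(A^*,A^*\cap A)$ is $m$-connected, then so is $(A\cup A^*,A)$.
\item[(C3)] If $(A'',A)$ is $m$-connected and $(A',A)$ is $(m-1)$-connected,
then $(A'',A')$ is $m$-connected.
\end{enumerate}

We also need three facts on semi-algebraic families.

\begin{enumerate}
\item[(T1)] Let $E\subset\R\times\R^r$ be a closed and bounded semi-algebraic
set, and $t\in\R$. Then $E_t\hookrightarrow E_{[t-\delta,t+\delta]}$ is a
homotopy equivalence for all small $\delta>0$.
\item[(T2)] Let $E(\tau)$, $0\le\tau\le1$, be an increasing family of sets whose
total space is semi-algebraic, closed and bounded. Then
$E(0)\hookrightarrow E(\tau)$ is a homotopy equivalence for all small $\tau>0$.
\item[(T3)] Let $E\subset\R^j\times\R^r$ be defined by conjunctions and
disjunctions of polynomial inequalities $g_a(Y,X)\ge0$, and let $E$ be bounded
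over every bounded subset of $\R^j$. Let $I\subset\R^j$ be a closed segment.
Suppose that at each point of $I\times\R^r$ the $X$-gradients of those $g_a$
which vanish there are linearly independent. Then $E_y\hookrightarrow E_I$ is a
homotopy equivalence for every $y\in I$.
\end{enumerate}

Fact (T1) is a standard consequence of triangulation and Hardt's triviality
theorem \cite[Chapter~9]{BCR}. It implies (T2), because the part of the total
space over $[0,\tau]$ deformation retracts onto its top fiber.

Over $\mathbb R$, fact (T3) is a case of Thom's first isotopy lemma
\cite[Part~I, \S1.5]{GM}. Indeed, over a slightly longer open segment, the sign
conditions on the $g_a$ form a Whitney stratification of $E$, and the projection
is proper and is a submersion on each stratum. To pass to any $\R$, fix the
formula and the degrees. The hypotheses of (T3) are first-order conditions on
the coefficients and on $I,y$. By Hardt's theorem over the real algebraic
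numbers, the conclusion is also such a condition, the same for all $\R$. So the
Tarski--Seidenberg principle applies.

The next lemma is the topological content of \eqref{eqn:recursion}.

\begin{lemma}[Sweeping lemma]\label{lem:sweep}
Let $Z\subset E\subset\R\times\R^r$ be closed and bounded semi-algebraic sets,
let $T\subset\R$ be finite, and let $m\ge0$. Suppose that:
\begin{enumerate}[(a)]
\item $(E_t,Z_t)$ is $m$-connected for $t\in T$, and $(m-1)$-connected for
$t\notin T$;
\item for every closed segment $I\subset\R\setminus T$ and every $t\in I$, the
inclusions $E_t\hookrightarrow E_I$ and $Z_t\hookrightarrow Z_I$ are homotopy
equivalences.
\end{enumerate}
Then $(E,Z)$ is $m$-connected.
\end{lemma}

\begin{proof}
Choose disjoint closed intervals $J$ centered at the points of $T$, so small
that (T1) applies to both $E$ and $Z$. By (a), each pair $(E_J,Z_J)$ is
$m$-connected. Put $Z'=Z\cup\bigcup_JE_J$. By (C2) and (C1), the pair $(Z',Z)$ is
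$m$-connected.

Take a closed interval whose interior contains all the $J$ and the projection of
$E$, and remove from it the interiors of the $J$. What is left is a disjoint
union of intervals $I=[a,b]$, $a<b$, which miss $T$. An endpoint of $I$ either
belongs to some $J$ or has an empty fiber. Hence
\[
E_I\cap Z'=Z_I\cup E_a\cup E_b .
\]
Let $A=Z_I\cup E_a$ and $A'=A\cup E_b$. By (b), $Z_I$ deformation retracts onto
$Z_a$, so $A$ deformation retracts onto $E_a$. By (b) again,
$A\hookrightarrow E_I$ is a homotopy equivalence. Since $A\cap E_b=Z_b$, the pair
$(A',A)$ is $(m-1)$-connected, by (a) and (C2). Now (C3) shows that
$(E_I,A')=(E_I,E_I\cap Z')$ is $m$-connected.

The sets $E_I$ are pairwise disjoint, and together with $Z'$ they cover $E$.
Adding them to $Z'$ one at a time and using (C2) and (C1) proves the lemma.
\end{proof}

\subsection{Algorithmic preliminaries}\label{subsec:prelim}

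In this subsection $Y=(Y_1,\ldots,Y_j)$, with $j\ge1$, are parameters, and
$X=(X_1,\ldots,X_r)$, with $r\ge0$, are the variables to be eliminated. We fix
positive integers $d_0,\ldots,d_r$ and assign the weights
\[
\wt(Y_1)=\cdots=\wt(Y_j)=1/d_0,\qquad\wt(X_\nu)=1/d_\nu\quad(1\le\nu\le r).
\]
The \emph{weight} of a polynomial is its weighted degree.

\subsubsection{An equation for the critical values}

\begin{lemma}\label{lem:elim}
Let $P_1,\ldots,P_c\in\D[Y,X]$ have weight at most $1$, where $1\le c\le r+1$.
Let $\Sigma$ be the set of $(y,\eps)\in\R^j\times\R^c$ for which there is
$x\in\R^r$ such that $P_a(y,x)+\eps_a=0$ for all $a$, and the vectors
$\nabla_XP_a(y,x)$ are linearly dependent. Put $\beta_0=30^{r+1}d_0\cdots d_r$.

One can compute, with complexity $\beta_0^{O(j+r)}$, a non-zero polynomial
$\Delta\in\D[Y,E_1,\ldots,E_c]$ which vanishes on $\Sigma$ and satisfies
$\deg_Y\Delta\le\beta_0$.
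\end{lemma}

\begin{proof}
\emph{Construction.}
Introduce variables $\Lambda_1,\ldots,\Lambda_c$ of weight $1$, and give weight
$0$ to $E=(E_1,\ldots,E_c)$ and to two further variables $U,T$. The non-negative
polynomial
\[
\Psi=\sum_{a=1}^c(P_a+E_a)^2
+\sum_{\nu=1}^r\Bigl(\sum_{a=1}^c\Lambda_a\frac{\partial P_a}{\partial X_\nu}\Bigr)^2
+\Bigl(\sum_{a=1}^c\Lambda_a^2-1\Bigr)^2
\]
has weight at most $4$. Write $W=(X,\Lambda)$. A point $z=(y,\eps)$ lies in
$\Sigma$ if and only if $\Psi(z,w)=0$ for some $w\in\R^{r+c}$.

Let $n_\nu=6/\wt(W_\nu)$, which is an even integer, and put
\[
G=\sum_\nu W_\nu^{n_\nu}/n_\nu,\qquad H=U\Psi+G .
\]
(We compute in $\D\otimes\Q$ and clear denominators at the end.) Modulo the ideal
generated by the derivatives $\partial H/\partial W_\nu$, we may replace
$W_\nu^{n_\nu-1}$ by $-U\,\partial\Psi/\partial W_\nu$. This lowers the weight by
at least $2$. Let $\mathcal M$ be the set of monomials $W^\alpha$ with
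$\alpha_\nu\le n_\nu-2$ for all $\nu$. Repeated replacement gives, for
$W^\alpha\in\mathcal M$, congruences
\begin{equation}\label{eqn:matrix}
H\,W^\alpha\equiv\sum_{W^\gamma\in\mathcal M}M_{\alpha\gamma}(U,Y,E)\,W^\gamma,
\qquad
\wt(M_{\alpha\gamma})\le6+\wt(W^\alpha)-\wt(W^\gamma).
\end{equation}
Let $\chi(T,U,Y,E)=\det(T\cdot\mathrm{Id}-M)$. It is monic in $T$, and hence
non-zero. Let $\chi_1(T,Y,E)$ be its leading coefficient with respect to $U$, and
let $\Delta(Y,E)\ne0$ be the leading coefficient of $\chi_1$ with respect to $T$.

\emph{Degree and complexity.}
In each term of the determinant the differences $\wt(W^\alpha)-\wt(W^\gamma)$
cancel, so $\wt(\chi)\le6\,\card(\mathcal M)$. Therefore
\[
\deg_Y\Delta\le6d_0\,\card(\mathcal M)
\le6d_0\cdot5^c\prod_{\nu=1}^r(6d_\nu)\le\beta_0 .
\]
Since $\wt(HW^\alpha)\le6(2r+2)$, each congruence in \eqref{eqn:matrix} is reached
after $O(r+1)$ rounds, in each of which every reducible monomial is rewritten
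once. Thus all polynomials that occur have $O(j+r)$ variables and degree
$\beta_0^{O(1)}$, and $M$ has size at most $\beta_0$. Computing $\chi$ by a
division-free algorithm \cite{Berkowitz} gives the stated complexity.

\emph{Vanishing on $\Sigma$.}
Evaluate \eqref{eqn:matrix} at a critical point $w$ of $H(u,z,\cdot)$. The vector
$(w^\alpha)_\alpha$ is non-zero, because $1\in\mathcal M$, so it is an
eigenvector of $M(u,z)$ with eigenvalue $H(u,z,w)$. Hence every critical value of
$H(u,z,\cdot)$ is a root of $\chi(\cdot,u,z)$.

Suppose now that $\Psi(z_0,w_0)=0$ and $\Delta(z_0)\ne0$. Choose a closed ball
$N$ centered at $z_0$ on which $\Delta$ has no zero. The set $\Sigma$ consists of
the critical values of the map
$(y,x)\mapsto(y,-P_1(y,x),\ldots,-P_c(y,x))$. By the semi-algebraic Sard theorem
\cite[Chapter~9]{BCR} it has empty interior, so we can pick
$z_1\in N\setminus\Sigma$.

Choose $t>G(w_0)$ so large that $\chi_1(t,\cdot)$ has no zero on $N$. On the
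closed and bounded set $\{G\le t\}$ the function $\Psi(z_1,\cdot)$ has a positive
minimum. We can therefore choose $u>0$ so large that $\chi(t,u,\cdot)$ has no
zero on $N$, and $H(u,z_1,w)>t$ for all $w$. Since $\Psi\ge0$ and $G$ has bounded
sublevel sets, the function
\[
\mu(z)=\min_wH(u,z,w)
\]
is well defined, semi-algebraic and continuous on $N$. We have
$\mu(z_0)\le G(w_0)<t<\mu(z_1)$, so $\mu(z)=t$ for some $z$ on the segment from
$z_0$ to $z_1$. Then $t$ is a critical value of $H(u,z,\cdot)$, and
$\chi(t,u,z)=0$. This contradicts the choice of $u$.
\end{proof}

\subsubsection{Bifurcation polynomials}

\begin{definition}
Let $\cP\subset\D[Y,X]$ be finite. A $\cP$-closed set $S\subset\R^j\times\R^r$ is
\emph{confined} if $S\subset\{B\ge0\}$ for some $B\in\cP$ such that
$\{B\ge-1\}$ is bounded over every bounded subset of $\R^j$.

A \emph{bifurcation polynomial} for $\cP$ is a non-zero $Q\in\D[Y]$ with the
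following property. For every confined $\cP$-closed set $S$, every closed segment
$I\subset\R^j$ on which $Q$ has no zero, and every $y\in I$, the inclusion
$S_y\hookrightarrow S_I$ is a homotopy equivalence.
\end{definition}

\begin{proposition}\label{prop:bif}
Let $\cP\subset\D[Y,X]$ consist of at most $s$ polynomials, each of weight at most
$1$, and put
\[
\beta=(60s)^{r+1}d_0d_1\cdots d_r .
\]
A bifurcation polynomial for $\cP$ of degree at most $\beta$ can be computed with
complexity $\beta^{O(j+r)}$.
\end{proposition}

\begin{proof}
We may assume that $\card(\cP)=s$. List the polynomials $\pm P$, $P\in\cP$, as
$P_1,\ldots,P_{2s}$. For each $A\subset\{1,\ldots,2s\}$ with
$1\le\card(A)\le r+1$, let $\Delta_A(Y,(E_a)_{a\in A})$ be the polynomial given by
Lemma~\ref{lem:elim} for $(P_a)_{a\in A}$. Order the monomials in the $E_a$
lexicographically, comparing the exponents of $E_{2s}$ first. Let
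$\Delta_A^0\in\D[Y]$ be the coefficient of the smallest monomial occurring in
$\Delta_A$, and put
\[
Q=\prod_A\Delta_A^0 .
\]
There are at most $(2s)^{r+1}$ factors, which gives the bounds on degree and
complexity.

Let $S,B,I,y$ be as in the definition. Describe $S$ by conjunctions and
disjunctions of inequalities $P_a\ge0$, and add the conjunct $B\ge0$. Fix an
integer $L\ge2$ larger than the degrees of all the $\Delta_A$. For $0\le\tau\le1$
put $\eps_a(\tau)=\tau^{L^a}$, and let $S(\tau)$ be the set obtained by replacing
each $P_a\ge0$ with $P_a+\eps_a(\tau)\ge0$. This is an increasing family with
closed total space, $S(0)=S$, and $S(\tau)\subset\{B\ge-1\}$. By (T2), for small
$\tau>0$ the inclusions
\begin{equation}\label{eqn:thick}
S_y\hookrightarrow S(\tau)_y,\qquad S_I\hookrightarrow S(\tau)_I
\end{equation}
are homotopy equivalences.

The substitution $E_a=\eps_a(\tau)$ sends distinct monomials of $\Delta_A$ to
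distinct powers of $\tau$, and preserves their order. So $\Delta_A(Y,\eps(\tau))$
is a power of $\tau$ times $\Delta_A^0(Y)+\tau R_A(Y,\tau)$, for some polynomial
$R_A$. As $\Delta_A^0$ has no zero on the closed and bounded set $I$, neither has
$\Delta_A(\cdot,\eps(\tau))$ for small $\tau>0$.

A linearly dependent family of vectors in $\R^r$ has a dependent subfamily with
at most $r+1$ members. Lemma~\ref{lem:elim} therefore shows that, for small
$\tau>0$, the polynomials $g_a=P_a+\eps_a(\tau)$ satisfy the hypothesis of (T3).
Hence $S(\tau)_y\hookrightarrow S(\tau)_I$ is a homotopy equivalence. By
\eqref{eqn:thick}, so is $S_y\hookrightarrow S_I$.
\end{proof}

\subsection{Algorithm for constructing the skeleta}

We return to the notation of Theorem~\ref{thm:main}. The following numbers will
bound the degrees of the polynomials $Q_{j,m}$.

\begin{notation}
Put $\kappa=120(s+2)d$. For $m,r\ge0$ let
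\[
c_m(r)=\binom{r+m+1}{m+1}+\sum_{t=2}^{m+1}\binom{r+t}{t},
\qquad N_m(r)=\kappa^{c_m(r)} .
\]
\end{notation}

The numbers $N_m(r)\ge\kappa$ are non-decreasing in $m$ and in $r$. The identity
$\sum_{r'=0}^r\binom{r'+t}{t}=\binom{r+t+1}{t+1}$ gives
\begin{equation}\label{eqn:c}
c_0(r)=r+1,\qquad
c_m(r)=\binom{r+2}{2}+\sum_{r'=0}^rc_{m-1}(r')\quad(m\ge1).
\end{equation}

\begin{algorithm}[Semi-algebraic skeleta]\label{alg:main}
\leavevmode

\noindent\textbf{Input:} $\cP\subset\D[X_1,\ldots,X_k]$ and $\ell$, as in
Theorem~\ref{thm:main}.

\noindent\textbf{Output:} polynomials $B,F_0,\ldots,F_\ell$, as in
Theorem~\ref{thm:main}.

\noindent\textbf{Procedure:}
\begin{enumerate}[1.]
\item\label{step:ball}
Using Proposition~\ref{prop:bif}, with one parameter $Y$ and all weights equal to
$1/(2d)$, compute a bifurcation polynomial $\sum_{a=0}^nq_aY^a$, $q_n\ne0$, for
$\cP\cup\{Y-\|X\|^2\}$. Put
\[
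B=|q_n|+\sum_{a=0}^n|q_a|-|q_n|\cdot\|X\|^2 .
\]

\item
Put $F_{j,-1}=1$ for $0\le j\le k$, and $F_{k,m}=0$ for $0\le m\le\ell$.

\item\label{step:loop}
For $j=k,k-1,\ldots,1$, put $r=k-j$ and do the following.
\begin{enumerate}[(a)]
\item
For $0\le m\le\ell$, use Proposition~\ref{prop:bif}, with parameters
$X_1,\ldots,X_j$, to compute a bifurcation polynomial
$Q_{j,m}\in\D[X_1,\ldots,X_j]$ for
\[
\cP\cup\{B,F_{j,m-1}\}.
\]
For $m=0$ take all weights equal to $1/(2d)$. For $m\ge1$ take
\begin{equation}\label{eqn:weights}
\wt(X_a)=\frac1{2^r\,N_{m-1}(\min(r,k-a))}\qquad(1\le a\le k).
\end{equation}
\item
Let $h$ be the homogeneous part of highest degree of $\prod_mQ_{j,m}$. Find
$v\in\{0,\ldots,\deg h\}^{j-1}$ with $h(v,1)\ne0$. Substitute $X_a+v_aX_j$ for
$X_a$, $1\le a<j$, in $\cP$ and in all polynomials computed so far.
\item
For $0\le m\le\ell$, put
\[
F_{j-1,m}=F_{j,m-1}\cdot\bigl(F_{j,m}+Q_{j,m}^2\bigr).
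\]
\end{enumerate}

\item\label{step:undo}
Undo all the substitutions, and output $B$ and $F_i=F_{0,i}$, $0\le i\le\ell$.
\end{enumerate}

\noindent\textbf{Complexity:} $(2sd)^{O(k\,e(k,\ell))}$.
\end{algorithm}

The vector $v$ exists because $h(X_1,\ldots,X_{j-1},1)$ is a non-zero polynomial
of degree at most $\deg h$. After the substitution, the coefficient of
$X_j^{\deg Q_{j,m}}$ in $Q_{j,m}$ is a non-zero constant. Consequently
\begin{equation}\label{eqn:finite}
Q_{j,m}(y,\cdot)\ \text{ has finitely many roots, for every }y\in\R^{j-1}.
\end{equation}
The substitution is a linear automorphism of $\R^j$, extended by the identity on
the other coordinates. It preserves segments in $\R^j$, so $Q_{j,m}$ remains a
bifurcation polynomial.

\begin{example}
Let $k=3$ and $\ell=1$. Then
\begin{align*}
\Zer(F_{0,0})&=\{Q_{1,0}=Q_{2,0}=Q_{3,0}=0\},\\
\Zer(F_{0,1})&=\{Q_{2,0}=Q_{3,0}=0\}\cup\{Q_{1,1}=Q_{3,0}=0\}
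\cup\{Q_{1,1}=Q_{2,1}=0\}.
\end{align*}
In the second line, the first set is a curve meeting every component of every
slice of $S\cap\BB$ by a plane $X_1=t$. The other two sets complete this to a
$1$-skeleton in each of the finitely many slices on which $Q_{1,1}$ vanishes.
\end{example}

\subsection{Degree bounds}

\begin{proposition}\label{prop:degree}
In Step~\ref{step:loop}(a), all members of $\cP\cup\{B,F_{j,m-1}\}$ have weight at
most $1$, and $\deg Q_{j,m}\le N_m(k-j)$. Moreover,
$\deg F_{0,i}\le(720\,sd)^{2e(k,i)}$.
\end{proposition}

\begin{proof}
By Step~\ref{step:loop}(c) and induction, $F_{j,m}$ is a polynomial expression of
degree at most $2^{k-j}$ in the $Q_{j',m'}$ with $j'>j$ and $m'\le m$. (The
expressions are constant for $j=k$ and at most quadratic for $j=k-1$. After that
the bound doubles at each stage.) Note also that the substitutions do not change
the degree of $Q_{j',m'}$, and that it remains a polynomial in
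$X_1,\ldots,X_{j'}$.

We prove the first two assertions by induction on $r=k-j$, for all $m$ together.
The members of $\cP\cup\{B\}$ have degree at most $2d\le\kappa$, and so they have
weight at most $1$. If $m=0$, then $F_{j,-1}=1$, and Proposition~\ref{prop:bif}
gives
\[
\deg Q_{j,0}\le\bigl(60(s+2)\cdot2d\bigr)^{r+1}=N_0(r).
\]

Let $m\ge1$. Consider $Q_{j',m'}$ with $j'>j$ and $m'\le m-1$. By induction its
degree is at most $N_{m-1}(k-j')$. Each variable $X_a$ occurring in it satisfies
$\min(r,k-a)\ge k-j'$. So, for the weights \eqref{eqn:weights}, $Q_{j',m'}$ has
weight at most $2^{-r}$, and $F_{j,m-1}$ has weight at most $1$. Now
Proposition~\ref{prop:bif} gives
\[
\deg Q_{j,m}\le\bigl(60(s+2)\bigr)^{r+1}\,2^{r(r+1)}\prod_{r'=0}^rN_{m-1}(r')
\le\kappa^{\binom{r+2}{2}}\prod_{r'=0}^rN_{m-1}(r')=N_m(r).
\]
Here we used $2^{r(r+1)}\le\kappa^{r(r+1)/2}$ and \eqref{eqn:c}.

Finally,
\[
c_i(k-1)\le2\sum_{t=0}^{i+1}\binom{k-1+t}{t}=2e(k,i).
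\]
Since $k\le e(k,i)$ and $\kappa\le360\,sd$, we conclude that
\[
\deg F_{0,i}\le2^kN_i(k-1)\le(2\kappa)^{2e(k,i)}\le(720\,sd)^{2e(k,i)}.\qedhere
\]
\end{proof}

\subsection{Correctness}

Write $V_{j,m}=\Zer(F_{j,m})$ and $\BB=\{B\ge0\}$. During the algorithm $\BB$ is
an ellipsoid, and it becomes a ball again in Step~\ref{step:undo}. All the
$F_{j,m}$ are non-negative, so Step~\ref{step:loop}(c) yields the recursion
\eqref{eqn:recursion}, with $V_{j,-1}=\emptyset$ and $V_{k,m}=\R^k$ for $m\ge0$.

\begin{proposition}[Skeleta of all fibers]\label{prop:fibers}
Let $S$ be a $\cP$-closed set and $E=S\cap\BB$. For $0\le j\le k$,
$0\le m\le\ell$ and every $y\in\R^j$:
\begin{enumerate}[(a)]
\item $V_{j,m-1}\subset V_{j,m}$;
\item $\dim(V_{j,m})_y\le m$;
\item the pair $\bigl(E_y,(E\cap V_{j,m})_y\bigr)$ is $m$-connected.
\end{enumerate}
\end{proposition}

\begin{proof}
The substitutions made after $F_{j,m}$ has been defined only permute the fibers
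over $\R^j$, so they do not affect the assertions for $j$. We use descending
induction on $j$. For $j=k$ the fibers are points and $V_{k,m}=\R^k$, so the
assertions hold. Assume them for some $j\ge1$ and all $m$.

By \eqref{eqn:recursion} and (a) for $j$, we have $V_{j-1,m}\subset V_{j,m}$, and
this also holds for $m=-1$. Thus
$V_{j-1,m-1}\subset V_{j,m-1}\subset V_{j-1,m}$, which is (a) for $j-1$.

Fix $y\in\R^{j-1}$, and let $T$ be the set of roots of $Q_{j,m}(y,\cdot)$. It is
finite by \eqref{eqn:finite}. By \eqref{eqn:recursion} and (a) for $j$,
\begin{equation}\label{eqn:cases}
(V_{j-1,m})_{(y,t)}=
\begin{cases}
(V_{j,m})_{(y,t)}&\text{if }t\in T,\\
(V_{j,m-1})_{(y,t)}&\text{if }t\notin T.
\end{cases}
\end{equation}
So $(V_{j-1,m})_y$ is the union of finitely many sets of dimension at most $m$,
and of a one-parameter family of sets of dimension at most $m-1$ (empty sets, if
$m=0$). This proves (b).

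For (c) we apply Lemma~\ref{lem:sweep} to $E_y$ and $(E\cap V_{j-1,m})_y$, viewed
as subsets of $\R\times\R^{k-j}$. Its hypothesis (a) follows from
\eqref{eqn:cases} and the induction hypothesis. Let $I\subset\R\setminus T$ be a
closed segment. By \eqref{eqn:cases}, the sets $E\cap V_{j-1,m}$ and
$E\cap V_{j,m-1}$ agree over $\{y\}\times I$. Both $E$ and $E\cap V_{j,m-1}$ are
confined $(\cP\cup\{B,F_{j,m-1}\})$-closed sets, and the bifurcation polynomial
$Q_{j,m}$ has no zero on $\{y\}\times I$. This gives hypothesis (b) of the lemma,
and (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the output of Algorithm~\ref{alg:main}. Part (b) is
Proposition~\ref{prop:degree}. Proposition~\ref{prop:fibers} with $j=0$ gives
part (a), and shows that $Z^{(i)}(S)$ is an $i$-skeleton of $S\cap\BB$.

It remains to compare $S\cap\BB$ with $S$. We have $\BB=\{\|x\|^2\le\rho\}$, where
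$\rho=1+\sum_a|q_a|/|q_n|$ exceeds every root of the bifurcation polynomial of
Step~\ref{step:ball}. Consider the confined set
\[
\widetilde S=\{(t,x)\in\R\times\R^k\mid x\in S,\ \|x\|^2\le t\}.
\]
For every $\rho'\ge\rho$, the inclusion
$\widetilde S_\rho\hookrightarrow\widetilde S_{[\rho,\rho']}$ is a homotopy
equivalence, and $\widetilde S_{[\rho,\rho']}$ deformation retracts onto
$\widetilde S_{\rho'}$ by increasing $t$. Hence
$S\cap\BB\hookrightarrow S\cap\{\|x\|^2\le\rho'\}$ is a homotopy equivalence for
all $\rho'\ge\rho$. This completes the proof of (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Put $N=(720\,sd)^{2e(k,\ell)}$. Step~\ref{step:ball} has complexity
$(2sd)^{O(k^2)}\le N^{O(k)}$. Step~\ref{step:loop} makes $k(\ell+1)$ calls to
Proposition~\ref{prop:bif}. By the proof of Proposition~\ref{prop:degree} we have
$\beta\le N$ in each of them, so each costs $N^{O(k)}$. The remaining work
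consists of arithmetic and linear substitutions with polynomials of degree at
most $kN$ in $k$ variables, and of $k$ searches through at most $(kN+1)^k$
vectors $v$. The total is $N^{O(k)}$. The second bound follows from
\eqref{eqn:e}.
\end{proof}

\begin{remark}
Work in the coordinates in force before Step~\ref{step:undo}, and let
$y\in\R^j$ with $j\le i$. Applying \eqref{eqn:cases} $j$ times shows that
$(V_{0,i})_y=(V_{j,m})_y$ for some $m\ge i-j$. So the pair
$((S\cap\BB)_y,Z^{(i)}(S)_y)$ is $(i-j)$-connected. For $i=j=1$ this says that
$Z^{(1)}(S)$ meets every component of every slice, as a roadmap does.
\end{remark}

\subsection{Proofs of Corollaries~\ref{cor:basic} and \ref{cor:conjecture}}

\begin{proof}[Proof of Corollary~\ref{cor:basic}]
Write $Z^{(i)}=Z^{(i)}(S)$. Since $W\cap Z^{(i)}=Z^{(i)}(W)$,
Theorem~\ref{thm:main} for $W$ and (C2) show that $(W\cup Z^{(i)},Z^{(i)})$ is
$i$-connected. Now (a) follows from (C3).

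For $q<i$, the outer terms of the exact sequence
\[
\HH_{q+1}(S,Z^{(i)};\Z)\to\HH_q(Z^{(i)},Z^{(i-1)};\Z)\to\HH_q(S,Z^{(i-1)};\Z)
\]
vanish by \eqref{eqn:vanishing}. As $\dim Z^{(i)}\le i$, the middle term also
vanishes for $q>i$, and for $q=i$ it is a subgroup of a free group of relative
simplicial chains. This proves (b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conjecture}]
Let $S$ be defined by a $\cP$-closed formula $\Phi$, with $sd\le C$. Then
$Z^{(i)}(S)$ is defined by the closed formula
$\Phi\wedge(B\ge0)\wedge(F_i\le0)$. By Theorem~\ref{thm:main} and \eqref{eqn:e},
its complexity is at most
\[
(s+2)(720\,C)^{4k^{i+1}}=C^{O(k^{i+1})}.
\]
The case $\ell=k-1$, together with \eqref{eqn:vanishing}, gives the existence
assertion of the conjecture. Theorem~\ref{thm:alg} gives the algorithmic one.
\end{proof}

\section{Proof of Theorem~\ref{thm:basis}}

We need the following known algorithms. In each of them $C'$ bounds the
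complexity of the input, and there are $O(k)$ variables.

\begin{enumerate}
\item[(A1)] A bounded number of blocks of quantifiers can be eliminated with
complexity ${C'}^{k^{O(1)}}$, and the resulting formula obeys the same bound
\cite[Chapter~14]{BPR}.
\item[(A2)] Formulas for all semi-algebraically connected components of a
semi-algebraic set can be computed with complexity ${C'}^{k^{O(1)}}$. Their number
and their complexities obey the same bound \cite[Chapter~16]{BPR}.
\item[(A3)] For each fixed $i$, given a continuous semi-algebraic map between
closed and bounded semi-algebraic sets, a matrix of the induced map on
$\HH_i(\cdot;\Q)$ can be computed with singly exponential complexity
\cite{BK-functor}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:basis}]
Homology is taken with coefficients in $\FF$. Apply Theorems~\ref{thm:main} and
\ref{thm:alg} with $\ell=i$, and let $Z=Z^{(i)}(S)$. By \eqref{eqn:vanishing},
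the map $\HH_i(Z)\to\HH_i(S)$ is surjective.

Let $M$ be the set of $z\in Z$ for which there are an open ball $O$ centered at
$z$ and a coordinate projection $\R^k\to\R^i$ whose restriction to $Z\cap O$ is
injective and open. Then $M$ is open in $Z$ and is an $i$-dimensional manifold.
It contains all $i$-dimensional strata of a smooth stratification of $Z$, so it
contains every open $i$-simplex of a triangulation of $Z$ compatible with $M$.

For each of the at most $2^k$ projections, the condition on $z$ is expressed by a
formula with a bounded number of quantifier blocks and $O(k)$ variables. Let
$(M_a)_{a\in\mathcal A}$ be the semi-algebraically connected components of $M$,
and for $A\subset\mathcal A$ put
\[
Z_A=\bigcup_{a\in A}\overline{M_a}.
\]
By (A1) and (A2), the cardinality of $\mathcal A$, the complexity of every $Z_A$,
and the cost of computing all the closures $\overline{M_a}$ are bounded by
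$C^{k^{i+O(1)}}$.

For the analysis only, fix a triangulation of $Z$ compatible with $M$. Since
$\dim Z\le i$, the space $\HH_i(Z)$ is the space of simplicial $i$-cycles. In the
connected manifold $M_a$, each open $(i-1)$-simplex is a face of exactly two
$i$-simplices, and any two $i$-simplices are joined by a chain of such
adjacencies. So a cycle which vanishes on one $i$-simplex of $M_a$ vanishes on
all of them. Recording the coefficient of one chosen $i$-simplex in each $M_a$
therefore identifies $\HH_i(Z)$ with a subspace of $\FF^{\mathcal A}$, in such a
way that
\[
\HH_i(Z_A)=\HH_i(Z)\cap\FF^A\qquad(A\subset\mathcal A).
\]

Choose $A$ minimal such that $\HH_i(Z_A)\to\HH_i(S)$ is surjective. This map is
then injective. Indeed, if an element of the kernel had a non-zero coordinate
$a$, then subtracting multiples of it would show that $a$ can be removed
from $A$.

Next choose $A_0\subset A$ maximal such that $\HH_i(Z_{A_0})=0$. For
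$a\in A\setminus A_0$, the space $\HH_i(Z_{A_0\cup\{a\}})$ is non-zero, and the
coordinate $a$ is injective on it. So it is spanned by one cycle $\gamma_a$, whose
coordinate $a$ we may take to be $1$. The cycles $\gamma_a$ are linearly
independent. They span $\HH_i(Z_A)$, because any element of this space differs
from a combination of them by an element of $\HH_i(Z_{A_0})=0$.

Let $A_a\subset A_0\cup\{a\}$ be the support of $\gamma_a$, which is the unique
minimal subset with $\HH_i(Z_{A_a})\ne0$. The sets $\Gamma_a=Z_{A_a}$, for
$a\in A\setminus A_0$, have all the required properties.

Finally, let $\FF=\Q$. The conditions defining $A$, $A_0$ and $A_a$ are monotone
under inclusion, so these sets can be found by removing or adding one index at a
time. This takes $O(\card(\mathcal A)^2+1)$ tests. Each test is decided by
applying (A3) to an inclusion $Z_{A'}\hookrightarrow S\cap\BB$ with
$A'\subset\mathcal A$. For fixed $i$ the total complexity is singly exponential.
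\end{proof}

\end{document}
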